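\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\Ric}{\mathbf{Ric}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{A splitting theorem for null complete closed spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theorem of Hawking and Penrose predicts an incomplete causal geodesic in a generic closed universe, but does not say whether this geodesic can be taken to be null. The known rigidity statements for it assume timelike completeness.

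We show that a null geodesically complete spacetime of dimension $n\geq3$ with compact Cauchy hypersurfaces and non-negative timelike Ricci curvature is a static product. This is Bartnik's splitting conjecture with null completeness in place of timelike completeness. The proof combines volume comparison with a maximum principle for Busemann functions. We also show that a point of finite lifetime forces null incompleteness under any lower bound on the timelike Ricci curvature, and we give a sharp bound on the affine length of null geodesics under the hypotheses of Hawking's theorem.
\end{abstract}
\maketitle

\section{Introduction}

Singularity theorems and splitting theorems are two outcomes of one comparison argument. A strict curvature inequality produces an incomplete geodesic, and the case of equality singles out the few spacetimes which escape. For closed universes obeying the \emph{strong energy condition}, that is, $\Ric(v,v)\geq0$ for timelike $v$, the basic result of the first kind is the following (\cite{HP}).

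\begin{thm*}[Hawking--Penrose theorem, closed case]
A spacetime with compact Cauchy hypersurfaces which satisfies the strong energy condition and the generic condition contains an incomplete causal geodesic.
\end{thm*}

The theorem leaves open whether a light ray has to end, or whether only massive observers are affected. Hawking's earlier theorem, which assumes a contracting Cauchy hypersurface, likewise produces only incomplete timelike geodesics.

Work on rigidity has concentrated on the timelike side as well. Bartnik conjectured that, without the generic condition, the only \emph{timelike} complete examples are static products (\cite{Bar}). The difficulty is that maximizing geodesics through a compact hypersurface may converge to a null line instead of a timelike one (\cite{EG}). Galloway and Vega proved the splitting under additional conditions on their Cauchy horospheres (\cite{GV1,GV2}), and Minguzzi reformulated the problem in terms of the domains of two Busemann functions (\cite{Min}). Galloway, Ling and Ohanyan obtained the splitting in dimension three, assuming both timelike and null completeness (\cite{GLO}). A proof of the conjecture was announced by McCann and Ohanyan (\cite{MO}); the later papers \cite{Min,GLO} still treat it as open, and we do not use it. All these splitting results assume timelike completeness.

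Our starting point is a theorem of Graf (\cite[Thms.~5.12 and 6.2]{Gra}), who extended a result of Galloway (\cite{Gal89}) to general curvature bounds. We state it for compact hypersurfaces; the notation is explained in section~\ref{sec:comp}.

\begin{thm*}[Hypersurface splitting theorem]
Let the timelike Ricci curvature be bounded below by $\kappa$, let $\Sigma$ be a compact Cauchy hypersurface with $H_\Sigma\leq\beta$, and assume $b_{\kappa,\beta}<\infty$. If there is a $\Sigma$-ray of length $b_{\kappa,\beta}$, or if the volume of $I^+(\Sigma)$ is maximal, then $I^+(\Sigma)$ is a warped product.
\end{thm*}

Two mechanisms are at work there. Comparison bounds the volume of the future in terms of its duration, and a maximum principle for a Busemann function (\cite{AGH}) spreads equality from one ray to the whole spacetime. We use the first to turn null completeness into information about timelike curves, and the second to obtain a splitting.

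\begin{thm*}[Splitting theorem for null complete spacetimes]
Let $(M,g)$ be a spacetime of dimension $n\geq3$ that
\begin{enumerate}
\item has compact Cauchy hypersurfaces,
\item satisfies the strong energy condition and
\item is null geodesically complete.
\end{enumerate}
Then $(M,g)$ is isometric to $(\R\times\Sigma,-dt^2\oplus h)$, where $(\Sigma,h)$ is a compact Riemannian manifold of non-negative Ricci curvature.
\end{thm*}

Thus the geodesic in the closed case of the Hawking--Penrose theorem can always be taken to be null. The theorem also extends the splitting result of \cite{GLO} to all dimensions $n\geq3$ and removes its assumption of timelike completeness. It does not contain Bartnik's original formulation, in which null completeness is not assumed.

Since we have no complete timelike ray to start from, we work with distances to a sequence of Cauchy hypersurfaces, as in \cite{GV1,MO,Min}. Other borrowed tools are Galloway's null splitting theorem (\cite{Gal00}), his foliation by surfaces of constant expansion (\cite{Gal08}), barriers for the Jang operator (compare \cite{Met}), and the ellipticity of the d'Alembertian on solutions of the eikonal equation (compare \cite{BGMOS}).

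\bigskip

The paper is organized as follows. Sections~\ref{sec:def} and \ref{sec:comp} contain definitions and comparison results. In section~\ref{sec:affine} we relate the affine length of null geodesics to spacetime volume and show that, under Hawking's hypotheses, almost every null geodesic is incomplete. In section~\ref{sec:life} we prove a local version: in a null complete spacetime, timelike curves of arbitrarily large length start at every point. Section~\ref{sec:barrier} provides a barrier which keeps Busemann functions from degenerating along a null line. The splitting theorem is proved in section~\ref{sec:split}.

\subsection*{Notation}
All spacetimes are smooth, connected, globally hyperbolic, of dimension $n\geq3$ and of signature $(-,+,\dots,+)$. Cauchy hypersurfaces are smooth and spacelike, with future unit normal $\nn$ and mean curvature $H=\tr\nabla\nn$. The timelike Ricci curvature is \emph{bounded below by $\kappa$} if $\Ric(v,v)\geq-(n-1)\kappa\,g(v,v)$ for all timelike $v$. Distances and norms of derivatives refer to an auxiliary Riemannian metric. We write $\omega$ for the area of the unit sphere $S^{n-2}$. For causality theory and limit curves we refer to \cite{BEE,ONe}. Every statement has a time dual, which we use without further comment.

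\section{Definitions}\label{sec:def}

The time separation $\tau(p,q)=\tau_p(q)$ is the supremum of the lengths of future directed causal curves from $p$ to $q$, and zero if there are none. For a compact Cauchy hypersurface $\Sigma$ we put $\tau_\Sigma(q)=\sup_{p\in\Sigma}\tau(p,q)$ on $J^+(\Sigma)$ and $\tau_\Sigma(q)=-\sup_{p\in\Sigma}\tau(q,p)$ on $J^-(\Sigma)$. These functions are continuous and are realized by maximizing geodesics. On $I^+(p)$ and $I^+(\Sigma)$, respectively, they are smooth with unit timelike gradient outside the cut locus, which is closed and has measure zero (\cite{TG,Tre}).

\begin{defn}[Lifetime]
The \emph{future lifetime} of $p$ is $T^+(p):=\sup_{q\in M}\tau(p,q)\in(0,\infty]$. The past lifetime $T^-(p)$ is defined dually.
\end{defn}

The reverse triangle inequality gives $T^+(p)\geq\tau(p,q)+T^+(q)$ for $p\leq q$.

\begin{defn}[Measure on null geodesics]
Let $\Sigma$ be a Cauchy hypersurface and let $\sigma$ be the standard measure on its unit tangent bundle $S\Sigma$. For $e\in S\Sigma$ let $\eta_e$ be the inextendible null geodesic with $\dot\eta_e(0)=\nn+e$, and let $\ell(e)\in(0,\infty]$ be the affine length of its future half. The words \emph{almost every null geodesic} refer to $\sigma$.
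\end{defn}

The time separation grows like a square root across a light cone. We will use this in the following form.

\begin{lem}\label{lem:sqrt}
Let $\eta$ be a future directed null geodesic and $y$ a smooth curve with $y(0)=\eta(0)$ and $g(\dot y(0),\dot\eta(0))<0$. For each small $\rho>0$ there is $c>0$ such that $\tau(\eta(-\rho),y(s))\geq c\sqrt s$ for all small $s>0$.
\end{lem}
\begin{proof}
Let $p=\eta(-\rho)$ lie in a convex neighborhood of $\eta(0)$ and put $Q(s)=-g(\exp_p^{-1}y(s),\exp_p^{-1}y(s))$. Then $Q(0)=0$, and $Q'(0)=-2\rho\,g(\dot y(0),\dot\eta(0))>0$ by the Gauss lemma. So for small $s>0$ the radial geodesic from $p$ to $y(s)$ is future directed timelike, of length $\sqrt{Q(s)}$.
\end{proof}

A \emph{null line} is an inextendible achronal null geodesic. The next result is \cite[Thm.~IV.1]{Gal00}, together with the description of $N$ given in its proof.

\begin{thm}[Null splitting]\label{thm:nullsplit}
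Let $M$ be null geodesically complete with $\Ric(v,v)\geq0$ for null $v$, and let $\eta$ be a null line. Then the connected components of $\partial I^+(\eta)$ and $\partial I^-(\eta)$ containing $\eta$ agree. They form a smooth, closed, totally geodesic null hypersurface $N$.
\end{thm}

\section{Comparison results}\label{sec:comp}

For $\kappa,\beta\in\R$ let $f=f_{\kappa,\beta}$ solve $f''+\kappa f=0$ with $f(0)=1$ and $f'(0)=\beta/(n-1)$. Let $b_{\kappa,\beta}\in(0,\infty]$ be its first positive zero. The following combines \cite[Thm.~8]{TG} with \cite[Cor.~3.5 and Thm.~6.2]{Gra}.

\begin{thm}[Area comparison and maximal volume]\label{thm:area}
Let the timelike Ricci curvature be bounded below by $\kappa$ and let $\Sigma$ be a Cauchy hypersurface with $H_\Sigma\leq\beta$. Then $\tau_\Sigma<b_{\kappa,\beta}$ on $I^+(\Sigma)$. If $\Sigma$ is compact, the part of $\{\tau_\Sigma=t\}$ outside the cut locus has area at most $f(t)^{n-1}\area\Sigma$. If moreover $b_{\kappa,\beta}<\infty$ and equality holds for almost every $t\in(0,b_{\kappa,\beta})$, then $I^+(\Sigma)$ is isometric to $(0,b_{\kappa,\beta})\times_f\Sigma$.
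\end{thm}

We also need the corresponding statements for points (see \cite{Tre} and \cite[Thm.~3.9]{Gra}).

\begin{thm}[Comparison for points]\label{thm:point}
If the timelike Ricci curvature is bounded below by $-k^2<0$, then up to the cut locus the Jacobian of $(t,w)\mapsto\exp_p(tw)$, for $w$ future unit timelike, is at most $(k^{-1}\sinh kt)^{n-1}$. If the strong energy condition holds, then $\Box\tau_p\geq-(n-1)/\tau_p$ on $I^+(p)$ outside the cut locus.
\end{thm}

\begin{lem}[Support functions]\label{lem:support}
Assume the strong energy condition. Let $\Sigma$ be a compact Cauchy hypersurface, $v=\tau_\Sigma$ and $v(x)\geq1$. Let $V\in T_xM$ be the unit tangent of a maximizer from $\Sigma$ to $x$.
\begin{enumerate}
\item Near $x$ there is a smooth function $\phi\leq v$ with $\phi(x)=v(x)$, $g(\nabla\phi,\nabla\phi)\equiv-1$, $\nabla\phi(x)=-V$ and $\Box\phi(x)\geq-2(n-1)/v(x)$.
\item For each compact $\mathcal C\subset TM$ there are $\rho,C>0$, independent of $\Sigma$, with the following property. If $V\in\mathcal C$, then $\nabla^2\phi(x)\geq-C$, and on the ball of radius $\rho$ about $x$ there is a smooth $\tilde\phi\leq v$ with $\tilde\phi(x)=v(x)$ and $|\nabla\tilde\phi|+|\nabla^2\tilde\phi|\leq C$.
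\end{enumerate}
\end{lem}
\begin{proof}
Let $p$ be the midpoint of the maximizer and $\phi=v(p)+\tau_p$. The maximizer extends to the past of $p$, so $x$ is not a cut point of $p$. Now (1) follows from the reverse triangle inequality and Thm.~\ref{thm:point}.

For (2) let $p'=\exp_x(-sV)$, where $s<1/2$ is small depending only on $\mathcal C$. Let $\tilde\phi(y)$ be $v(p')$ plus the length of the radial geodesic from $p'$ to $y$. The bounds on $\tilde\phi$ follow from compactness of $\mathcal C$. Finally $\tilde\phi\leq\phi$ near $x$ with equality at $x$, so $\nabla^2\phi(x)\geq\nabla^2\tilde\phi(x)$.
\end{proof}

\section{The affine length of null geodesics}\label{sec:affine}

The link between volume and null geodesics is a formula of Santal\'o type.

\begin{lem}\label{lem:santalo}
Let $\Sigma$ be a Cauchy hypersurface and $U\subset M$ a measurable set. Let $X$ be a measurable future unit timelike vector field and $w\geq0$ a measurable function on $U$. With $E:=-g(X,\dot\eta_e)$ one has
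\begin{equation}\label{eq:santalo}
\int_{S\Sigma}\int_{\eta_e^{-1}(U)}w\,E^{2-n}\,d\lambda\,d\sigma(e)=\omega\int_Uw\,d\vol .
\end{equation}
\end{lem}
\begin{proof}
On the bundle of future null vectors $\xi$ consider the Liouville measure, which in an orthonormal frame is $d\mu=d\vol\,d^{n-1}\xi/\xi^0$. It does not depend on the frame and is invariant under the geodesic flow (\cite{Ehl}). We integrate the function which equals $w$ on $\{\xi\in TM|_U:-g(X,\xi)\leq1\}$ and vanishes elsewhere. Using frames with time leg $X$ we obtain $\frac{\omega}{n-2}\int_Uw\,d\vol$.

On the other hand, each flow line crosses $\Sigma$ exactly once, and transversally. Write its tangent there as $\xi=\eps(\nn+e)$. By invariance, $d\mu=\eps^{n-2}\,d\eps\,d\sigma\,ds$, where $s$ is the flow parameter. The affine parameter of $\eta_e$ is $\lambda=\eps s$, and the condition $-g(X,\xi)\leq1$ becomes $\eps E\leq1$. Since $\int_0^{1/E}\eps^{n-3}d\eps=E^{2-n}/(n-2)$, the claim follows.
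\end{proof}

In particular, almost every null geodesic meets a given set of measure zero only for a set of parameters of measure zero. Suppose that $u$ is one of the functions $\tau_p$, $\tau_\Sigma$ and that $X=-\nabla u$ off the cut locus. Then, for almost every $e$, the nondecreasing function $u\circ\eta_e$ has derivative $E$ almost everywhere on $\{u\circ\eta_e>0\}$. Recall also that the integral of the derivative of a nondecreasing function is at most its increment.

\begin{thm}[Affine length comparison]\label{thm:affine}
Let the timelike Ricci curvature be bounded below by $\kappa$ and let $\Sigma$ be a compact Cauchy hypersurface with $H_\Sigma\leq\beta$. Assume $I:=\int_0^{b_{\kappa,\beta}}f_{\kappa,\beta}\,dt<\infty$. Then
\begin{equation}\label{eq:affine}
\frac1{\sigma(S\Sigma)}\int_{S\Sigma}\ell^{\,n-1}\,d\sigma\leq I^{n-1}.
\end{equation}
In particular, almost every null geodesic is future incomplete. If $b_{\kappa,\beta}<\infty$, equality holds if and only if $I^+(\Sigma)\cong(0,b_{\kappa,\beta})\times_{f_{\kappa,\beta}}\Sigma$.
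\end{thm}
\begin{proof}
Take $U=I^+(\Sigma)$ and $X=-\nabla\tau_\Sigma$, and write $f$ for $f_{\kappa,\beta}\circ\tau_\Sigma$. For almost every $e$ the preceding remarks give $\int_0^{\ell(e)}fE\,d\lambda\leq I$. By H\"older's inequality,
\[
\ell(e)^{n-1}\leq\Big(\int_0^{\ell(e)}fE\,d\lambda\Big)^{n-2}\int_0^{\ell(e)}(fE)^{2-n}d\lambda\leq I^{n-2}\int_0^{\ell(e)}(fE)^{2-n}d\lambda .
\]
We integrate over $S\Sigma$ and use \eqref{eq:santalo}, the coarea formula and Thm.~\ref{thm:area}:
\[
\int_{S\Sigma}\ell^{\,n-1}d\sigma\leq I^{n-2}\,\omega\int_{I^+(\Sigma)}f^{2-n}\,d\vol\leq I^{n-1}\,\omega\area\Sigma .
\]
This is \eqref{eq:affine}. Equality forces equality in the area comparison for almost every $t$, so Thm.~\ref{thm:area} gives the warped product. Conversely, in the warped product $d\lambda=f\,dt$ along $\eta_e$, so $\ell\equiv I$.
\end{proof}

Hawking's hypotheses are $\kappa=0$ and $\beta<0$, for which $I=(n-1)/(2|\beta|)$.

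\section{Null incompleteness for points of finite lifetime}\label{sec:life}

We now drop the hypersurface. Comparison does not directly bound the volume of $I^+(p)$ in terms of $T^+(p)$, because the set of unit timelike vectors at $p$ is not compact. We get around this by passing to a point where the lifetime is differentiable in one direction. At such a point, almost maximal geodesics have bounded velocity.

\begin{thm}[Finite lifetime]\label{thm:life}
Let the timelike Ricci curvature be bounded below by some constant, and let $T^+(p)<\infty$. Then there is $y\in I^+(p)$ such that $I^+(y)$ has finite volume and almost every null geodesic meeting $I^+(y)$ is future incomplete. In particular, $M$ is future null incomplete.
\end{thm}
\begin{proof}
Let $c$ be a future directed unit speed timelike curve starting at $p$. The function $T^+\circ c$ is finite and nonincreasing, hence differentiable at some $t_0>0$. Put $x=c(t_0)$, $e=\dot c(t_0)$ and $T=T^+(x)$. Then there is $A$ with
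\begin{equation}\label{eq:lip}
T^+(c(t_0-\delta))\leq T+A\delta\quad\text{for all small }\delta>0 .
\end{equation}

We claim that there are $\eps\in(0,T)$ and $B$ such that every future directed unit speed timelike geodesic $\gamma$ from $x$ of length greater than $T-\eps$ satisfies $-g(\dot\gamma(0),e)\leq B$. If not, there are such geodesics $\gamma_i$ with lengths $L_i\to T$ and $B_i:=-g(\dot\gamma_i(0),e)\to\infty$. After passing to a subsequence, $\dot\gamma_i(0)/B_i$ converges to a null vector $\xi$ with $g(\xi,e)=-1$. For small fixed $\rho>0$ the points $q_i=\gamma_i(\rho/B_i)$ converge to $q=\exp_x(\rho\xi)$. Hence
\[
T^+(c(t_0-\delta))\geq\tau(c(t_0-\delta),q_i)+L_i-\rho/B_i\longrightarrow\tau(c(t_0-\delta),q)+T .
\]
By Lem.~\ref{lem:sqrt}, $\tau(c(t_0-\delta),q)$ is at least a positive multiple of $\sqrt\delta$. This contradicts \eqref{eq:lip} and proves the claim.

Choose $y$ with $\tau_x(y)>T-\eps$. On $U=I^+(y)$ we have $T-\eps<\tau_x\leq T$. So every point of $U$ is reached by a maximizing geodesic from $x$ of length at most $T$ whose initial velocity lies in a fixed compact set. Thm.~\ref{thm:point} now gives $\vol U<\infty$.

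Apply Lem.~\ref{lem:santalo} with $X=-\nabla\tau_x$ and $w=1$. For almost every null geodesic $\eta$ we find $\int_{\eta^{-1}(U)}E^{2-n}d\lambda<\infty$, and also $\int_{\eta^{-1}(U)}E\,d\lambda\leq T$. Since $1\leq E+E^{2-n}$, the set $\eta^{-1}(U)$ has finite measure. A null geodesic which meets $U$ stays in $U$, so almost all of these are future incomplete. They form a non-empty open set, which has positive measure.
\end{proof}

Points with a future of finite volume were studied by Garc\'ia-Heveling (\cite{GH}), who obtained them under Hawking's hypotheses.

\begin{cor}
Let the timelike Ricci curvature be bounded below by $\kappa$. Then $M$ is future null incomplete if $\kappa>0$, or if $M$ has a Cauchy hypersurface, compact or not, with $H_\Sigma\leq\beta$ and $b_{\kappa,\beta}<\infty$.
\end{cor}
\begin{proof}
In the first case $T^+\leq\pi/\sqrt\kappa$ (\cite[Thm.~11.9]{BEE}). In the second, $T^+\leq b_{\kappa,\beta}$ on $I^+(\Sigma)$ by Thm.~\ref{thm:area}.
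\end{proof}

\begin{example}
Some curvature bound is needed. The metric $-dt^2+t^{-2}h$ on $(-\infty,0)\times\Sigma$, with $\Sigma$ compact, is future null complete, although all future lifetimes are finite.
\end{example}

\section{A barrier along a null line}\label{sec:barrier}

In this section and the next, $M$ has compact Cauchy hypersurfaces, satisfies the strong energy condition and is null geodesically complete. By \cite{BS} we may write $M=\R\times\Sigma$, where the $t$-lines are timelike and the slices $\Sigma_t$ are Cauchy hypersurfaces. We identify $\Sigma$ with $\Sigma_0$. On the region between $\Sigma_{-j}$ and $\Sigma_j$ define
\[
v_j:=\tau_{\Sigma_{-j}},\qquad u_j:=-\tau_{\Sigma_j}.
\]
For $p\leq q$ the reverse triangle inequality gives
\begin{equation}\label{eq:rti}
v_j(q)\geq v_j(p)+\tau(p,q),\qquad u_j(p)\geq u_j(q)+\tau(p,q).
\end{equation}
These continuous functions increase with $j$ and converge pointwise to $T^-$ and $T^+$. Both lifetimes are infinite by Thm.~\ref{thm:life}. So Dini's argument shows that
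\begin{equation}\label{eq:infty}
v_j\to\infty\ \text{ and }\ u_j\to\infty\quad\text{uniformly on compact sets.}
\end{equation}
This will take the place of timelike completeness.

Let $\eta$ be a null line and $N$ the hypersurface from Thm.~\ref{thm:nullsplit}. Each generator of $N$ crosses $\Sigma$ once, so $C:=N\cap\Sigma$ is a compact connected hypersurface of $\Sigma$. Let $\nu$ be its unit normal in $\Sigma$ for which $\nn+\nu$ is tangent to $N$. Since $g(-\nu,\nn+\nu)=g(\nn,\nn+\nu)$, the vectors $-\nu$ and $\nn$ point to the same side of $N$. Hence, near $C$, the side of $-\nu$ lies in $I^+(N)\subset I^+(\eta)$ and the other side lies in $I^-(N)\subset I^-(\eta)$.

For a hypersurface of $\Sigma$ close to $C$ we again write $\nu$ for the corresponding normal, and $\theta$ for the expansion in the direction $\nn+\nu$. On $C$ we have $\theta=0$.

\begin{lem}[Collar]\label{lem:collar}
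There are $r_0>0$ and a smooth function $r$ without critical points on a collar $\{|r|\leq r_0\}\cong[-r_0,r_0]\times C$ in $\Sigma$ such that
\begin{enumerate}
\item $\{r=0\}=C$, $\{r>0\}\subset I^+(\eta)$ and $\{r<0\}\subset I^-(\eta)$,
\item the level sets of $r$ have $\theta\geq0$ for $0\leq r\leq r_0$.
\end{enumerate}
\end{lem}
\begin{proof}
We first construct the foliation, following \cite{Gal08}. For small $\zeta\in C^{2,\alpha}(C)$ let $\theta[\zeta]$ be the expansion of the normal graph of $-\zeta\nu$ in $\Sigma$. The linearization $L$ of this operator at $0$ is the Laplacian of $C$ plus terms of lower order. It has a real simple principal eigenvalue $\mu$, for which both $L$ and its adjoint have a positive eigenfunction (\cite[Lem.~4.1]{AMS}). Let $\varphi>0$ be the one for $L$.

If $\mu\neq0$ we take the graphs of $r\varphi$, which have $\theta=r\mu\varphi+O(r^2)$. If $\mu=0$, consider the map $(\zeta,k)\mapsto(\theta[\zeta]-k,\int_C\zeta)$ on $C^{2,\alpha}(C)\times\R$. Its linearization has index zero. It is also injective: pairing $L\zeta=k$ with the adjoint eigenfunction gives $k=0$, so $\zeta$ is a multiple of $\varphi$, which vanishes if $\int_C\zeta=0$. The inverse function theorem and elliptic regularity give a smooth family $\zeta_r$ with $\theta[\zeta_r]$ constant and $\partial_r\zeta_r|_{r=0}$ a positive multiple of $\varphi$. In both cases we get a collar satisfying (1), and on each leaf $\theta$ is either negative everywhere or non-negative everywhere.

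It remains to rule out that $\theta<0$ on $C'=\{r=r_1\}$ for some $r_1\in(0,r_0)$. For this we adapt Penrose's argument. Put $G=I^+(\eta)$, $Z=\{0\leq r\leq r_1\}$ and
\[
K=(\Sigma\cap\overline G)\setminus\{0\leq r<r_1\}.
\]
The set $K$ is compact, so $J^+(K)$ is closed. A causal curve which starts in $\overline G$ and ends in $\partial G$ lies entirely in $\partial G$. As $N$ is a component of $\partial G$ and $K\cap N=\emptyset$, it follows that $J^+(K)\cap N=\emptyset$.

Fix $t>0$. Consider a path which runs in $Z$ from $C'$ to the point $\eta\cap\Sigma$ and then along $\eta$ to $\Sigma_t$. Push it up to $\Sigma_t$ along the $t$-lines. The new path lies in $G$ except for its endpoint, starts in $I^+(K)$, and ends in $N$. So it contains a point $y\in G\cap\partial J^+(K)\cap\Sigma_t$. There is a null geodesic $\gamma$ from some $z\in K$ to $y$ which avoids $I^+(K)$.

Suppose $z\in\partial G$, and let $w$ be the last point of $\gamma$ on $\partial G$. Every later point of $\gamma$ lies in $G\cap I^+(\Sigma)$. Since $\eta$ reaches $I^-(\Sigma)$, such a point lies in the timelike future of a point of $G\cap\Sigma$. That point is not in $K$, so it is in $Z$. By closedness, $w\in J^+(Z)$. As $w\notin G$ and $Z\setminus C\subset G$, we get $w\in J^+(C)$, and therefore $w\in N$. This contradicts $J^+(K)\cap N=\emptyset$.

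Thus $z\in G$. By \cite[Thm.~10.51]{ONe}, $z$ is not an interior point of $K$ in $\Sigma$, so $z\in C'$. By the same theorem, $\gamma$ is normal to $C'$ and has no focal point before $y$. Its direction is $\nn+\nu$, because the other null normal enters $I^+(K)$ at once. Since $\theta<0$ on $C'$ and $M$ is null complete, each of these normal geodesics has a focal point within affine parameter $(n-2)/\min_{C'}|\theta|$. So $y$ lies in a compact set which does not depend on $t$. This is impossible for large $t$.
\end{proof}

Let $h$, $\bar\nabla$ and $k_{ij}=g(\nabla_i\nn,\partial_j)$ be the metric, connection and second fundamental form of $\Sigma$. For a smooth function $\phi$ on an open subset of $\Sigma$ consider the Jang type operator
\[
\mathcal H[\phi]:=\Big(h^{ij}-\frac{\phi^i\phi^j}{1+|\bar\nabla\phi|^2}\Big)\Big(\sqrt{1+|\bar\nabla\phi|^2}\,k_{ij}-\bar\nabla_i\bar\nabla_j\phi\Big),
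\]
where $\phi^i=h^{ij}\partial_j\phi$ and the norm is that of $h$.

\begin{lem}\label{lem:jang}
If $v_j|_\Sigma-\phi$ has a local maximum at $x$ and $v_j(x)\geq1$, then $\mathcal H[\phi](x)\leq2(n-1)/v_j(x)$.
\end{lem}
\begin{proof}
Let $\phi_1$ be the support function of Lem.~\ref{lem:support}(1) and $W=-\nabla\phi_1$. Along $\Sigma$ we have $W=\sqrt{1+|\bar\nabla\phi_1|^2}\,\nn-\bar\nabla\phi_1$. The symmetric tensor $\nabla W$ annihilates $W$, so $\operatorname{div}W$ is its trace over $W^\perp$. The projections of the vectors $\partial_i$ to $W^\perp$ have Gram matrix $h_{ij}+\partial_i\phi_1\partial_j\phi_1$, whose inverse is the first factor in $\mathcal H[\phi_1]$. The second factor is $g(\nabla_iW,\partial_j)$. Hence $\mathcal H[\phi_1]=-\Box\phi_1\leq2(n-1)/v_j(x)$ at $x$. Finally, $\phi_1|_\Sigma-\phi$ has a local maximum at $x$, so $\mathcal H[\phi](x)\leq\mathcal H[\phi_1](x)$.
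\end{proof}

\begin{prop}[Barrier]\label{prop:barrier}
There are $\Lambda_0>0$ and a smooth, strictly increasing function $\psi$ with $\psi(0)=0$ and $\psi(r_0)=1$ such that the following holds. Let $a,c_j\in\R$ and $\Lambda\geq\Lambda_0$. Suppose that, along a subsequence, $b_j:=v_j-c_j$ satisfies $b_j\leq a+\Lambda$ on $\Sigma$ and $\limsup_j\max_Lb_j\leq a$ for every compact $L\subset I^-(\eta)$. Then, along this subsequence,
\[
\limsup_jb_j\leq a+\Lambda\psi(r)\quad\text{on }\{0\leq r\leq r_0\}.
\]
\end{prop}
\begin{proof}
Let $\psi(r)=(1-e^{-Ar})/(1-e^{-Ar_0})$, so that $\psi''=-A\psi'$, and let $\phi=\Lambda\psi(r)$. Then $\bar\nabla\phi=-B\nu$ with $B=\Lambda\psi'|\bar\nabla r|$. Write $\tr'$ for the trace over the leaves, so that $\theta=\tr'k+\tr'\bar\nabla\nu$. We compute
\begin{multline*}
\mathcal H[\phi]=B\theta+\big(\sqrt{1+B^2}-B\big)\tr'k+\frac{k(\nu,\nu)}{\sqrt{1+B^2}}\\
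+\frac{B}{1+B^2}\Big(A|\bar\nabla r|-\frac{\bar\nabla^2r(\nu,\nu)}{|\bar\nabla r|}\Big).
\end{multline*}
Where $B\geq1$ this gives $\mathcal H[\phi]\geq B\theta+B^{-1}\big(\tfrac12A|\bar\nabla r|-C_0\big)$, with $C_0$ independent of $A$ and $\Lambda$. Fix $A$ so that the bracket is positive on the collar. Then fix $\Lambda_0$ so that $B\geq1$ on the collar for $\Lambda\geq\Lambda_0$.

By Lem.~\ref{lem:collar}, $\mathcal H[\phi]>0$ on $\{0\leq r\leq r_0\}$. By continuity, $\mathcal H[\phi]$ has a positive lower bound on $\{-\delta\leq r\leq r_0\}$ for all small $\delta>0$. In view of Lem.~\ref{lem:jang} and \eqref{eq:infty}, for large $j$ the maximum of $b_j-\phi$ over this set is attained on its boundary. On $\{r=r_0\}$ we have $b_j-\phi\leq a$. On $\{r=-\delta\}\subset I^-(\eta)$ we have $b_j-\phi\leq a-\Lambda\psi(-\delta)+o(1)$. Now let $j\to\infty$ and then $\delta\to0$.
\end{proof}

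\section{A splitting theorem for null complete spacetimes}\label{sec:split}

We use the barrier twice. First it shows that the Busemann function obtained from the $v_j$ is finite on a whole Cauchy hypersurface. Then it shows that almost maximizing curves cannot become null. Splitting a maximizer where it crosses $\Sigma_t$ shows that
\begin{equation}\label{eq:upper}
v_j\leq\max_{\Sigma_t}v_j+\max(\tau_{\Sigma_t},0)\qquad(|t|<j).
\end{equation}

\begin{prop}\label{prop:finite}
Let $b_j=v_j-\max_\Sigma v_j$. There are $t>0$ and a subsequence along which $b_j$ is locally uniformly bounded on $I^+(\Sigma_t)$.
\end{prop}
\begin{proof}
By \eqref{eq:upper}, the $b_j$ are locally uniformly bounded above. Pass to a subsequence which converges in $[-\infty,\infty)$ at each point of a countable dense set $Q$, and for which points of $\Sigma$ with $b_j=0$ converge to some $x_0$. Let
\[
F:=I^+\big(\{q\in Q:\lim b_j(q)>-\infty\}\big).
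\]
By \eqref{eq:rti}, the $b_j$ are locally uniformly bounded on $F$, they tend to $-\infty$ locally uniformly on $M\setminus\overline F$, and $I^+(x_0)\subset F$. It suffices to show that $F$ contains some $\Sigma_t$ with $t>0$. Suppose it does not. The slices are connected, so $\partial F$ meets $\Sigma_t$ for every $t>0$.

Fix $t>0$ and $y\in F\cap I^+(\Sigma_{-t})$. Let $z_j$ be the point where a maximizer from $\Sigma_{-j}$ to $y$ crosses $\Sigma_{-t}$. Then $b_j(z_j)\geq b_j(y)-\tau_{\Sigma_{-t}}(y)$ is bounded below. So the $z_j$ accumulate at a point of $\overline F\cap\Sigma_{-t}\cap J^-(y)$. Since $\Sigma_{-t}$ is compact and the causal relation is closed, this set is also non-empty for $y\in\partial F\cap\Sigma_t$. In that case the connecting causal curve lies in $\partial F$.

Thus the closed achronal set $\partial F$ contains a causal curve from $\Sigma_{-t}$ to $\Sigma_t$ for every $t>0$. These curves cross the compact set $\Sigma$, and a limit curve is a null line $\eta\subset\partial F$. We have $I^+(\eta)\subset F$ and $I^-(\eta)\cap\overline F=\emptyset$. So Prop.~\ref{prop:barrier} applies with $a=-\Lambda$ for every $\Lambda\geq\Lambda_0$. It gives
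\[
\limsup_jb_j\leq-\Lambda\big(1-\psi(r)\big)\quad\text{on }\{0<r<r_0\}\subset F .
\]
Letting $\Lambda\to\infty$ contradicts the boundedness of $b_j$ at points of $F$.
\end{proof}

Let $D_j$ be the maximal length of a causal curve from $\Sigma_{-j}$ to $\Sigma_j$ and put
\[
w_j:=u_j+v_j-D_j .
\]
Then $w_j\leq0$, with equality along a curve of length $D_j$.

\begin{prop}[Maximum principle]\label{prop:max}
Let $U$ be a connected open set containing some $\Sigma_t$. Suppose that, along a subsequence, $b_j=v_j-c_j$ is locally uniformly bounded on $U$ for certain constants $c_j$. Then, along a further subsequence, $w_j\to0$ and $b_j\to b$ locally uniformly on $U$. The limit $b$ is smooth, and $\nabla b$ is a parallel unit timelike vector field.
\end{prop}
\begin{proof}
\emph{Step 1: velocities are bounded where $w_j$ is small.} Let $L\subset U$ be compact. We claim that there are $\eps_0>0$ and a compact set $\mathcal C\subset TM$ such that the following holds for large $j$: if $x\in L$ and $w_j(x)\geq-\eps_0$, then all maximizers from $\Sigma_{-j}$ to $x$ and from $x$ to $\Sigma_j$ have their unit tangent at $x$ in $\mathcal C$.

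Otherwise, along a subsequence, there are $x_j\to x\in L$ with $w_j(x_j)\to0$ and concatenations $\gamma_j$ of two such maximizers, one of whose unit tangents at $x_j$ diverges. We may assume $b_j(x_j)\to a\in\R$. The length of $\gamma_j$ is $D_j+w_j(x_j)$. So each subarc of $\gamma_j$ is maximizing up to an error $|w_j(x_j)|$, and $v_j$ differs from arc length along $\gamma_j$ by at most this error.

A limit curve $\eta$ through $x$ is therefore inextendible and maximizing, hence an unbroken geodesic. It is null on one side of $x$, so it is a null line. By upper semicontinuity of length, $b_j(p_j)\to a$ whenever $p_j\in\gamma_j$ converge to some $p\in\eta$. Now \eqref{eq:rti} gives $\limsup b_j\leq a$ uniformly on compact subsets of $I^-(\eta)$, and
\[
\liminf_jb_j(y)\geq a+\tau(p,y)\qquad\text{for }p\in\eta,\ y\in I^+(p).
\]
By \eqref{eq:upper}, the $b_j$ are bounded above on $\Sigma$. So Prop.~\ref{prop:barrier} applies with some large $\Lambda$ and yields $\tau(p,y)\leq\Lambda\psi(r(y))$ for all $p\in\eta$ and all $y\in\{0\leq r\leq r_0\}$. Let $y=y(s)$ leave the point $\eta\cap\Sigma$ in the direction $-\nu$. The right hand side is then $O(s)$, which contradicts Lem.~\ref{lem:sqrt}. This proves the claim.

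\emph{Step 2: $w_j$ tends to zero.} Each $w_j$ has a zero on $\Sigma_t$. Pass to a subsequence along which these zeros converge. Then
\[
\mathcal Z:=\{x\in U:\text{there are }x_j\to x\text{ with }w_j(x_j)\to0\}
\]
is non-empty and closed in $U$. We show that it is open.

Let $x\in\mathcal Z$, and apply Step 1 to a compact neighborhood of $x$. Lem.~\ref{lem:support}(2), used at $x_j$ for $v_j$ and for $u_j$, shows that $w_j\geq-\eps_0$ on a small closed coordinate ball $B$ about $x$ for large $j$. So this lemma applies at every point of $B$, and $v_j$ and $u_j$ are uniformly Lipschitz and uniformly semiconvex on $B$. Let $w$ be a uniform limit of a subsequence of $w_j$ on $B$. Then $w\leq0$ and $w(x)=0$.

Suppose $w(z)<0$ for some $z\in B$. We argue as in \cite{EH}. Let $B'$ be the concentric ball with $z\in\partial B'$, and choose Euclidean coordinates with $x=0$ and $z$ on the positive $y_1$-axis. For large $m$ the function $\varrho=y_1-m\sum_{i\geq2}y_i^2$ is negative on $\partial B'\cap\{w=0\}$. For a unit timelike vector $X$ the form $g_X:=g^{-1}+2X\otimes X$ is positive definite; we write $\tr_X$ for contraction with it. Since $d\varrho\neq0$, for large $\alpha$ the function $\chi=e^{\alpha\varrho}-1$ satisfies $\tr_X\nabla^2\chi\geq1$ on $B'$ for all unit timelike $X\in\mathcal C$.

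For small $\eps>0$ the function $w+\eps\chi$ is negative on $\partial B'$ and zero at $x$. So $w_j+\eps\chi$ has an interior maximum at some $y_j\in B'$ for large $j$ in the subsequence. Let $\phi_1\leq v_j$ and $\phi_2\leq u_j$ be the support functions at $y_j$ from Lem.~\ref{lem:support}, and let $X=-\nabla\phi_1(y_j)\in\mathcal C$. Then $\phi_1+\phi_2+\eps\chi$ has a local maximum at $y_j$, and so $X=\nabla\phi_2+\eps\nabla\chi$ there. Because $\nabla^2\phi_i(\nabla\phi_i,\cdot)=0$, we obtain at $y_j$
\begin{align*}
0&\geq\tr_X\nabla^2(\phi_1+\phi_2+\eps\chi)\\
&=\Box\phi_1+\Box\phi_2+2\eps^2\nabla^2\phi_2(\nabla\chi,\nabla\chi)+\eps\tr_X\nabla^2\chi\\
&\geq-\frac{2(n-1)}{v_j}-\frac{2(n-1)}{u_j}-C'\eps^2+\eps,
\end{align*}
with $C'$ independent of $j$ and $\eps$. For $\eps<1/C'$ and $j\to\infty$ this contradicts \eqref{eq:infty}.

Hence $w_j\to0$ uniformly on $B$. So $\mathcal Z$ is open, $\mathcal Z=U$, and $w_j\to0$ locally uniformly.

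\emph{Step 3: the limit.} By the Arzel\`a--Ascoli theorem, a subsequence of $b_j$ converges locally uniformly to some $b$. Then $u_j-D_j+c_j\to-b$. Both $b$ and $-b$ are locally semiconvex, so $b\in C^{1,1}_{\mathrm{loc}}(U)$.

Let $b$ be twice differentiable at $x$, and let $\chi$ be a smooth function such that $b-\chi$ has a strict local maximum at $x$. Then $b_j-\chi$ has local maxima at points $y_j\to x$. If $\phi_1$ is the support function of $v_j$ at $y_j$, then $\nabla\chi=\nabla\phi_1$ is unit timelike there, and $\tr_{\nabla\chi}\nabla^2\chi\geq\Box\phi_1\geq-o(1)$. We let $j\to\infty$, and then let $\nabla^2\chi(x)$ tend to $\nabla^2b(x)$. This shows $g(\nabla b,\nabla b)=-1$ and $\tr_{\nabla b}\nabla^2b\geq0$ at $x$. The same argument for $u_j$ gives the opposite inequality.

So $\tr_{\nabla b}\nabla^2b=0$ almost everywhere. This is a linear elliptic equation for $b$ with Lipschitz coefficients. By \cite[Thm.~9.19]{GT} and bootstrapping, $b$ is smooth. As $\nabla^2b(\nabla b,\cdot)=0$, the equation says $\Box b=0$, and Bochner's formula gives
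\[
0=g(\nabla^2b,\nabla^2b)+\Ric(\nabla b,\nabla b).
\]
The first term is the squared norm of the restriction of $\nabla^2b$ to the spacelike space $(\nabla b)^\perp$, and the second is non-negative. Hence $\nabla^2b=0$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{thm:main}
Let $(M,g)$ be null geodesically complete, have compact Cauchy hypersurfaces and satisfy the strong energy condition. Then $(M,g)$ is isometric to $(\R\times\Sigma,-dt^2\oplus h)$, where $(\Sigma,h)$ is compact and has non-negative Ricci curvature.
\end{thm}
\begin{proof}
By Prop.~\ref{prop:finite} we may apply Prop.~\ref{prop:max} to $U=I^+(\Sigma_t)$ for some $t$. Along the resulting subsequence, $u_j-D_j+c_j$ converges locally uniformly on $U$. In particular it is bounded on $\Sigma_{t+1}$. By \eqref{eq:rti} and the time dual of \eqref{eq:upper}, it is then locally uniformly bounded on $J^-(\Sigma_{t+1})$, and hence on $M$. The time dual of Prop.~\ref{prop:max}, with $U=M$, now gives a smooth function $b$ on $M$ such that $W=-\nabla b$ is a parallel unit timelike field.

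Every integral curve of $W$ meets $\Sigma$ exactly once, which defines a smooth projection $\pi:M\to\Sigma$. The tensor $g+db^2$ annihilates $W$ and is invariant under its flow. So it equals $\pi^*h$ for a Riemannian metric $h$ on $\Sigma$. The map $(b,\pi)$ is injective and is a local isometry into $(\R\times\Sigma,-dt^2\oplus h)$. By null completeness, its image contains every null geodesic of the product which meets it. Any two points of the product can be joined by a broken null geodesic, so the map is onto. Finally, for an $h$-unit vector $e$ the Ricci curvature of $h$ in the direction $e$ equals $\Ric(\partial_t+e,\partial_t+e)\geq0$.
\end{proof}

For globally hyperbolic spacetimes this decides the causal character of the incomplete geodesic in all cases of the Hawking--Penrose theorem.

\begin{cor}
Let $M$ satisfy the strong energy condition. Suppose that it contains a compact achronal edgeless set, or a compact trapped surface, or a point whose future (or past) null geodesics all reconverge. Then $M$ is null geodesically incomplete or a static product with compact spatial factor. If the generic condition holds, $M$ is null geodesically incomplete.
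\end{cor}
\begin{proof}
Assume null completeness. In each case $M$ contains a compact achronal topological hypersurface: the given set, or the boundary of the future (or past) of the surface or point. As in Penrose's theorem, the Cauchy hypersurfaces are then compact (\cite[Thm.~14.61]{ONe}), and Thm.~\ref{thm:main} applies. In a product the generic condition fails along the $t$-lines.
\end{proof}

In particular, a four-dimensional vacuum spacetime with compact Cauchy hypersurfaces is flat or null geodesically incomplete.

\begin{example}
De Sitter space shows that the strong energy condition in Thm.~\ref{thm:main} cannot be weakened to the null energy condition. The flat cone $-dt^2+t^2h$, $t>0$, over a closed hyperbolic manifold shows that null completeness in one time direction is not enough.
\end{example}

\end{document}
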